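\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\core}{\operatorname{core}}
\newcommand{\II}{\mathrm{II}}

\begin{document}

\title{Volume, tunnels and cusps of hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The first of our two main results is:

\begin{theorem}\label{thm:tunnel}
Every orientable cusped hyperbolic $3$-manifold $N$ of finite volume has tunnel number
\[
\tau(N)<1.93\,\Vol(N).
\]
\end{theorem}

The tunnel number is the least number of disjoint properly embedded arcs in the compact core of $N$ whose exterior is a handlebody. That handlebody has genus $\tau(N)+1$. Known estimates for drilling out a geodesic carry the bound over to closed manifolds:

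\begin{corollary}\label{cor:genus}
The Heegaard genus of an orientable finite-volume hyperbolic $3$-manifold $M$ is less than $1+1.93\Vol(M)$ if $M$ is cusped, and less than $1+5.83\Vol(M)$ if $M$ is closed. The same bounds hold for the rank of $\pi_1(M)$ and for the dimension of $H_1(M)$ over any field.
\end{corollary}

Some linear bound on Heegaard genus follows from the work of J{\o}rgensen and Thurston (see \cite{kr}), but its constant comes from the Margulis lemma and is enormous. Shalen \cite{sh} raised the problem of finding realistic bounds for genus and rank. For homology, Agol, Leininger and Margalit \cite{alm} obtained a usable constant from the $\log 3$ theorem. Guzman and Shalen improved it to $\dim H_1(M;\mathbb{F}_p)<168.602\Vol(M)$ in \cite{gs1}, and in \cite{gs2} they reached about $158$, for rank as well, under restrictions on the subgroups of $\pi_1(M)$.

Our constants are within a small factor of the best possible ones. The punctured torus bundle with monodromy $R^2L^2$ has volume $3.66\ldots$ and first homology $\BZ\oplus(\BZ/2)^2$, so $1.93$ cannot be replaced by $0.54$. The Weeks manifold has genus two, so $5.83$ cannot be replaced by $1.06$.

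Let $V_3=1.0149\ldots$ and $V_8=3.6638\ldots$ be the volumes of the regular ideal tetrahedron and octahedron. Our second result is:

\begin{theorem}\label{thm:cusps}
Let $N$ be an orientable finite-volume hyperbolic $3$-manifold with $n\ge5$ cusps. Then the cusp neighborhoods bounded by tori of area $\pi$ have embedded and pairwise disjoint interiors, and
\[
\Vol(N)\ge\frac{\pi}{\sqrt3}\,V_3\,n>1.84\,n.
\]
\end{theorem}

The least volume $v_n$ of an orientable $n$-cusped manifold was found by Cao and Meyerhoff \cite{cm} for $n=1$, by Agol \cite{ag} for $n=2$, and by Yoshida \cite{yo} for $n=4$. For general $n$ the best lower bound we know of is Adams' inequality $v_n\ge V_3n$ of 1988 \cite{ad}. Cyclic covers of the Whitehead link complement give $v_n\le(n-1)V_8$, and Agol \cite{ag} conjectured that $v_n/n\to V_8$. We do not prove this conjecture, but we obtain it up to a factor of two:

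\begin{corollary}\label{cor:vn}
For every $n\ge5$ we have $V_8/2<v_n/n<V_8$.
\end{corollary}

The inequality of Theorem \ref{thm:cusps} is false for $n=2$, $3$ and $4$, as the Whitehead link, the three-component chain link and the link $8^4_2$ show. For $n=5$ it gives $9.20\ldots$, while the conjectured minimum is $10V_3=10.14\ldots$.

Both proofs start from the picture behind the Mom technology of Gabai, Meyerhoff and Milley \cite{gmm}. As the cusp neighborhoods expand, collisions between two horoballs create $1$-handles and collisions among three create $2$-handles. In \cite{gmm}, following \cite{cm}, the first few collisions are analyzed by computer. Here we follow the expansion to its end. At time $t$ the moving front consists of flat pieces meeting along circular creases. If $\Theta(t)$ is the total angle of these circular arcs, then the volume equals $\int\Theta\,dt$ and the cusp area is at least $2\int e^{-2t}\Theta\,dt$. The Gauss--Bonnet theorem bounds $\Theta$ below in terms of the genus of the front. Applied in a covering space with at most two distinguished cusps, this gives Theorem \ref{thm:cusps}.

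For Theorem \ref{thm:tunnel} we choose tunnels greedily, in the manner of Gromov's short bases \cite{gr}. Each tunnel is dual to a growing wall along which two parts of the front are colliding. For a definite time after a wall appears, no third part can reach it. As long as the wall lifts to $\BH^3$, it contributes at least $2\pi$ to $\Theta$. A wall which quickly ceases to lift yields an annulus or M\"obius band with boundary on a much earlier front, and the cost of all such walls is bounded by the genus of that front. Neither theorem uses the Margulis lemma or a computer.

Section 2 sets up the notation, and Section 3 contains the geometric estimates. Theorem \ref{thm:cusps} is proved in Section 4. Section 5 constructs the tunnels and their walls, and Section 6 deals with the annuli. In Section 7 we complete the proof of Theorem \ref{thm:tunnel} and give some consequences.

\section{Definition of the spine and its cores}

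From now on $N=\BH^3/\Gamma$ is orientable, cusped and of finite volume. For a horoball $B$ let $h_B$ be the signed distance from $\partial B$, negative inside $B$. The distance $d(A,B)$ between two horoballs is also signed, and is negative when they overlap.

\begin{definition}
Choose one $\Gamma$-orbit of horoballs for each cusp of $N$, with overlaps allowed. A \emph{horoball system} consists of a subgroup $H\le\Gamma$ and a nonempty union $\cB$ of finitely many $H$-orbits of these horoballs, such that $H$ contains the stabilizer $\Gamma_B$ of each $B\in\cB$.

The system is \emph{maximal} if $H=\Gamma$, every cusp is represented, the horoballs have disjoint interiors, and each is tangent to another.
\end{definition}

Expanding the cusps one at a time produces a maximal system.

Given a system, call $h=\min_{B\in\cB}h_B$ the \emph{height}; it descends to $\BH^3/H$. The convex polyhedra $\{h=h_B\}$ form a locally finite tiling of $\BH^3$. Let $\tilde P$ be its $2$-skeleton and let $P=\tilde P/H$. For each $t$, only finitely many cells of $P$ meet $\{h\le t\}$. We call $t$ \emph{regular} if it is not the minimum of $h$ on a vertex, edge or face of $P$. For a maximal system $P$ is the Ford spine, dual to the Epstein--Penner decomposition \cite{ep}. It is then a finite complex with compact cells, and its regular neighborhood is a compact core of $N$.

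A face $F$ of $\tilde P$ separates the polyhedra of two horoballs $A$ and $B$, and lies in the plane $\Pi=\{h_A=h_B\}$. The \emph{center} of $F$ is the point where $\Pi$ meets the geodesic joining the ideal points of $A$ and $B$; it need not lie in $F$. Put $o(F)=d(A,B)/2$. At a point of $\Pi$ at distance $r$ from the center,
\begin{equation}\label{eq:height}
h_A=h_B=o(F)+\log\cosh r .
\end{equation}
Suppose $e$ is an edge of $F$, and $C\ne A,B$ is a horoball whose polyhedron contains $e$. In the hyperboloid model $e^{h_C}-e^{h_A}$ is a linear function. It vanishes on $e$ and is positive in the interior of $F$, so
\begin{equation}\label{eq:beyond}
h_C<h_A\quad\text{on the open half-plane of $\Pi$ beyond $e$.}
\end{equation}

By \eqref{eq:height}, $F\cap\{h=t\}$ lies on a circle about the center of $F$.

\begin{definition}
Let $\phi_F(t)\in[0,2\pi]$ be the angular measure of $F\cap\{h=t\}$ in this circle. Let $\Theta(t)$ be the sum of $\phi_F(t)$ over the faces of $P$.
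\end{definition}

Now suppose that the system is maximal, and let $\cF$ be a set of faces of $P$. The \emph{valence} of an edge in $\cF$ is the number of times faces of $\cF$ run over it. We call $\cF$ \emph{reduced} if no edge has valence exactly one. A union of reduced sets is reduced, so $\cF$ has a largest reduced subset $\core\cF$. It is reached by repeatedly deleting a face which has an edge of valence one. Write $|\cF|$ for the union of the closed faces in $\cF$, and $Z(\cF)$ for a thin regular neighborhood of $|\cF|$. Put
\[
\cF(t)=\core\{F: o(F)\ge t\}.
\]

We need two measures of complexity. For a closed orientable surface $S$, let $G(S)$ be the sum of $\max(0,g-1)$ over the genera $g$ of its components. For a compact orientable $3$-manifold $Z$ without closed components, let $\tau(Z)$ be the least number of $2$-handles in a decomposition of $Z$ into $0$-, $1$- and $2$-handles. This is additive over components. Passing to the cocores of the $2$-handles shows that it is the tunnel number when $Z$ is the compact core of $N$. We abbreviate $\tau(Z(\cF))$ to $\tau(\cF)$.

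Since handles can be reordered by index, attaching a $0$- or $1$-handle does not increase $\tau$, and attaching a $2$-handle increases it by at most one. Collapsing a polyhedron does not change its regular neighborhood. Hence
\begin{equation}\label{eq:tau}
\tau(\cF)\le\tau(\core\cF),\qquad \tau(\cF)\le\tau(\cF-\{F\})+1 .
\end{equation}
We write $Z|A$ for the result of cutting $Z$ along a properly embedded surface $A$. If $A$ is an annulus, then $Z$ is recovered from $Z|A$ by attaching a $1$-handle and a $2$-handle, so $\tau(Z)\le\tau(Z|A)+1$.

Finally we recall some standard facts about a complete orientable hyperbolic $3$-manifold. An embedded sphere bounds a ball. An embedded torus bounds a solid torus, a product neighborhood of a cusp, or a compact region contained in a ball. Each of these regions has finite volume, and its fundamental group has abelian image in that of the manifold.

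\section{Geometrical lemmas}

The first two lemmas hold for every horoball system.

\begin{lemma}\label{lem:integrals}
Let $\alpha$ be the sum of the areas of the tori $\partial B/\Gamma_B$, with one $B$ taken from each $H$-orbit in $\cB$. Then
\[
\alpha\ge2\int_{-\infty}^\infty e^{-2t}\Theta(t)\,dt .
\]
If the system is maximal, then $\Vol(N)=\int_0^\infty\Theta(t)\,dt$.
\end{lemma}

\noindent\emph{Proof:} Place $A\in\cB$ at $\{y\ge1\}$ in the upper half-space model, so that $h_A=-\log y$. Each face of the polyhedron of $A$ lies on a hemisphere whose top is the center of the face. In cylindrical coordinates $(\rho,\phi,y)$ about the axis of this hemisphere, $\rho^2+y^2$ is constant on the face and $y=e^{-t}$. Thus the vertical projection of the face to $\partial A$ has area element
\[
\rho\,d\rho\,d\phi=e^{-2t}\,dt\,d\phi ,
\]
and the column above this element has volume $\rho\,d\rho\,d\phi/(2y^2)=\frac12\,dt\,d\phi$. The projections of the faces have disjoint interiors, and for a maximal system the columns fill the polyhedron. Summing over both sides of every face of $P$ gives both statements. \qed

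\begin{lemma}\label{lem:gb}
If $t$ is regular, then $S=\{h=t\}$ is a closed surface in $\BH^3/H$, and $\Theta(t)\ge2\pi G(S)$.
\end{lemma}

\noindent\emph{Proof:} The set $S$ is a closed subset of the images of finitely many tori, so it is compact. As $t$ is regular, at each point of $S$ there is a direction in which all the functions $h_B$ attaining the minimum have positive derivative. Hence $S$ is a surface.

The spine cuts $S$ into flat horospherical regions. These meet along arcs or circles in the faces of $P$, and at vertices on the edges of $P$. In the coordinates of the previous proof, a region lies in the plane $y=e^{-t}$, outside the circles in which the hemispheres meet that plane. So an arc of angular measure $\phi$ has total geodesic curvature $-\phi$ on each of its two sides. At a vertex, the tangent cone to $\{h\ge t\}$ is an intersection of half-spaces, so the angles of the regions there sum to at most $2\pi$.

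If the arcs on a component of genus $g$ have total angular measure $\Theta_0$, the Gauss--Bonnet theorem now gives $2\pi(2-2g)\ge-2\Theta_0$. Also $\Theta_0\ge0$. Summing over the components proves the lemma. \qed

\bigskip
For the remainder of this section the system is maximal.

\begin{lemma}\label{lem:polygon}
Let $B_1,\ldots,B_k$ be the horoballs whose polyhedra contain an edge $e$ of $\tilde P$, in cyclic order. There are points $p_1,\ldots,p_k$ in cyclic order on a Euclidean circle such that $|p_i-p_j|=e^{d(B_i,B_j)/2}$ for $i\neq j$. The diameter of the circle is at most $e^t$, where $t$ is the minimum height on $e$.
\end{lemma}

\begin{definition}
Let $\delta=\log(2/\sqrt3)$, and for $b>0$ let
\[
a(b)=-\tfrac12\log\bigl(4(1-e^{-2b})\bigr).
\]
\end{definition}

Note that $a(b)>0$ for $b<\delta$, and that $a(\delta)=0$.

\begin{corollary}\label{cor:two}
Suppose $e$ contains a point of height at most $s+b$, where $0\le b<\delta$. Then at most two faces around $e$ have $o(F)\ge s$. If two of them do, then $b>0$ and every other face around $e$ has $o(F)\le s-a(b)$.
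\end{corollary}

\noindent\emph{Proof:} Take $x\in e$ of height $t$, and let $u_i$ be the unit vector at $x$ pointing to the ideal point of $B_i$. Let $\theta$ be the angle between $u_i$ and $u_j$, and let $r$ be the distance from $x$ to the geodesic joining the corresponding ideal points. The formula for the angle of parallelism and \eqref{eq:height} give
\[
\sin(\theta/2)=1/\cosh r=e^{d(B_i,B_j)/2-t}.
\]
So the points $p_i=\frac12e^tu_i$ have the required distances, and they lie on a sphere of diameter $e^t$. The functions $h_{B_i}$ agree along $e$, so the $u_i$ all have the same component in the direction of $e$. Hence the $p_i$ lie on a circle. The wedge along $e$ belonging to $B_i$ consists of the directions closest to $u_i$, so the two cyclic orders agree. This proves the lemma.

For the corollary, scale the polygon $p_1\cdots p_k$ by $e^{-s}$. Its sides then have lengths $e^{o(F)-s}$ and its circle has diameter $D\le e^b$. Write $e^{-b}=\cos\eta$ with $0\le\eta<\pi/6$. A side which cuts off an arc of angle $\psi$ has length $D\sin(\psi/2)$, and these angles sum to $2\pi$. A side of length at least $1$ has $\psi\ge\pi-2\eta>2\pi/3$, so there are at most two such sides. If there are two, then each other side has $\psi\le4\eta$, and hence length at most
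\[
e^b\sin2\eta=2\sin\eta=2\sqrt{1-e^{-2b}} .
\]
Since $k\ge3$ this forces $b>0$, and the last expression is $e^{-a(b)}$. \qed

\begin{lemma}\label{lem:center}
If $F$ minimizes $o$ in a reduced set $\cF$, then $F$ contains its center.
\end{lemma}

\begin{corollary}\label{cor:gb}
Put $G(t)=G(\partial Z(\cF(t)))$. Then $2\pi\int_{-\infty}^\infty G(t)\,dt\le\Vol(N)$.
\end{corollary}

\noindent\emph{Proof:} Lift $F$ to a face between $A$ and $B$, and suppose that its center $m$ lies beyond an edge $e$ of $F$. In the hyperboloid model write $e^{h_B(x)}=-\langle x,w_B\rangle$ with $w_B$ a null vector. Then $-\langle w_A,w_B\rangle=2e^{d(A,B)}$ and $w_A+w_B=2e^{o(F)}m$. For any other horoball $C$ around $e$, pairing with $w_C$ and using \eqref{eq:beyond} gives
\[
e^{d(A,C)}+e^{d(B,C)}=e^{o(F)+h_C(m)}<e^{2o(F)}=e^{d(A,B)} .
\]
Consider the side of the polygon of Lemma \ref{lem:polygon} which corresponds to $F$. The inequality says that the open disk having this side as a diameter contains all the remaining vertices. So every other side is strictly shorter, and no other face around $e$ projects to a face of $\cF$. Then $e$ has valence one, a contradiction. This proves the lemma.

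It follows that if a reduced set consists of faces contained in $\{h\ge t\}$, then all of its faces have $o(F)\ge t$. Together with \eqref{eq:height}, this shows that $\cF(t)$ is the core of the set of faces contained in $\{h\ge t\}$.

For $t\le0$ the surface $\partial Z(\cF(t))$ consists of tori, so $G(t)=0$. Let $t>0$ be regular. The manifold $Z_t=\{h\ge t\}$ deformation retracts to $P\cap Z_t$ along the geodesics coming from the cusps. If a face $F$ is not contained in $Z_t$, radial projection from an interior point of the convex set $F\cap\{h<t\}$ retracts $F\cap Z_t$ to $\partial F\cap Z_t$. After collapsing to the core we find that $Z_t$ is homotopy equivalent to the union of $|\cF(t)|$ and a graph in $P$. Let $Z'$ be a regular neighborhood of this union.

Every complementary component of $Z_t$ or of $Z'$ contains an end of $N$. So a component of either manifold which has a sphere in its boundary is a ball. For both manifolds, therefore, $G$ of the boundary is the sum of $\max(0,-\chi)$ over the components of the manifold. Hence $G(\partial Z_t)=G(\partial Z')$. Now $Z'$ is obtained from $Z(\cF(t))$ by attaching $0$- and $1$-handles, which cannot decrease $G$ of the boundary. Thus $2\pi G(t)\le\Theta(t)$ by Lemma \ref{lem:gb}, and the corollary follows from Lemma \ref{lem:integrals}. \qed

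\bigskip
When two horoballs collide in isolation they contribute exactly $2\pi$ to $\Theta$. The last lemma of this section says that any collision with a bounded region of contact contributes at least as much, however many horoballs take part.

\begin{lemma}\label{lem:wall}
Let $W$ be a finite nonempty set of faces of $\tilde P$, each of which meets $\{h<t\}$. Suppose that no edge meeting $\{h<t\}$ lies in exactly one face of $W$. Then
\[
\sum_{F\in W}\phi_F(t)\ge2\pi .
\]
\end{lemma}

\noindent\emph{Proof:} For a face $F\in W$ between $A$ and $B$, let $\Lambda_F=\{h_A\le t\}\cap\{h_B\le t\}$. This is a compact convex lens. It is bounded by two horospherical disks which meet along a circle, its \emph{rim}, and the rim contains $F\cap\{h=t\}$.

We claim that a point $q$ of the rim which is not in $F$ belongs to another lens $\Lambda_{F'}$ with $F'\in W$, and is not on the rim of that lens. Join $q$ by a segment to an interior point of $F$ of height less than $t$. The segment leaves $F$ at a point of height less than $t$, on an edge $e$ beyond which $q$ lies. By hypothesis a second face $F'\in W$ contains $e$; let $A'$ and $B'$ be its horoballs. By \eqref{eq:beyond} we have $h_{A'}(q)\le t$ and $h_{B'}(q)\le t$. At least one of these is strict because $\{A',B'\}\ne\{A,B\}$. This proves the claim.

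Let $K$ be the convex hull of the union of the lenses, and let $S$ be the boundary of the $1$-neighborhood of $K$. Then $S$ is a convex sphere of class $C^{1,1}$. Its second fundamental form $\II\ge0$ exists almost everywhere, and the Gauss--Bonnet theorem gives
\begin{equation}\label{eq:hull}
\int_S(\det\II-1)\,dA=4\pi .
\end{equation}
Take $y\in S$ at which $\II$ exists, and let $q$ be the nearest point of $K$. If $K'\subset K$ is a closed convex set containing $q$, then the boundary of its $1$-neighborhood touches $S$ from the inside at $y$. Its second fundamental form at $y$ therefore dominates $\II$, and its determinant dominates $\det\II$. By the claim, one of three cases occurs.

\smallskip
\noindent\emph{Case 1: $q$ lies in no lens.} Then $q$ is not an extreme point of $K$, and we take $K'$ to be a geodesic segment with $q$ in its interior. This gives $\det\II\le\tanh1\coth1=1$.

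\smallskip
\noindent\emph{Case 2: $q$ lies in a lens but not on its rim.} Take $K'$ to be that lens. The comparison surface is a horosphere near $y$, so again $\det\II\le1$.

\smallskip
\noindent\emph{Case 3: $q\in F\cap\{h=t\}$ for some $F\in W$.} Take $K'=\Lambda_F$. The comparison surface consists of two flat caps and a band of revolution lying over the rim, so the band has total curvature $4\pi$. On the band one principal curvature is $\coth1$, and the other is at least $\tanh1$ because $\Lambda_F$ is convex. So the intrinsic curvature of the band is non-negative. By rotational symmetry, the points $y$ of this case which belong to a given $F$ contribute at most $2\phi_F(t)$ to \eqref{eq:hull}.

\smallskip
Adding the three cases gives $4\pi\le2\sum_{F\in W}\phi_F(t)$. \qed

\section{Bounding the cusp areas}

The goal of this section is Theorem \ref{thm:cusps}, which follows from:

\begin{proposition}\label{prop:pair}
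For each cusp of $N$ choose the orbit of horoballs $B$ for which $\partial B/\Gamma_B$ has area $\pi$. If $A\ne B$ are two of these horoballs and $\langle\Gamma_A,\Gamma_B\rangle$ has infinite index in $\Gamma$, then $A$ and $B$ have disjoint interiors.
\end{proposition}

The closest earlier statement is \cite[Lemma 4.3]{acs}. There Agol, Culler and Shalen use the $\log3$ theorem to show that, under a freeness hypothesis, a single maximal cusp has volume at least $\pi$. Such bounds cannot be added, since the individually maximal neighborhoods of different cusps may overlap.

\medskip
\noindent\emph{Proof:} Let $H=\langle\Gamma_A,\Gamma_B\rangle$, and consider the horoball system formed by the $H$-orbits of $A$ and $B$. There are at most two orbits, so $\alpha\le2\pi$ in Lemma \ref{lem:integrals}. Put $o=d(A,B)/2$, and let $t>o$ be regular.

The set $U=\{h<t\}\subset\BH^3/H$ is the image of two overlapping open horoballs. So it is connected and has finite volume, and its fundamental group has non-abelian image. Suppose that every component of $\{h=t\}$ is a sphere or a torus. Then each component bounds a region of finite volume whose fundamental group has abelian image, and $U$ must lie outside this region. These regions together with $U$ therefore make up all of $\BH^3/H$. This is impossible, because $\BH^3/H$ has infinite volume.

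Hence some component has genus at least two, and $\Theta(t)\ge2\pi$ by Lemma \ref{lem:gb}. By Lemma \ref{lem:integrals},
\[
2\pi\ge\alpha\ge4\pi\int_o^\infty e^{-2t}\,dt=2\pi e^{-2o},
\]
and so $o\ge0$. \qed

\bigskip
\noindent\emph{Proof of Theorem \ref{thm:cusps}:} By Poincar\'e duality the first Betti number of $N$ is at least $n\ge5$. So every subgroup of $\Gamma$ with four generators has infinite index, and Proposition \ref{prop:pair} applies to every pair of horoballs. This gives $n$ cusp neighborhoods with embedded and disjoint interiors, each of volume $\pi/2$. By B\"or\"oczky's bound for horoball packings \cite{bo} (see also \cite{me}), they occupy at most the fraction $\sqrt3/(2V_3)$ of $\Vol(N)$. This proves the theorem. Corollary \ref{cor:vn} follows because $V_8/2<1.84$. \qed

\section{Finding a tunnel system}

Fix a maximal horoball system for the rest of the paper. Let $\cF_1$ be the set of all faces of $P$, which is reduced. If $\cF_k$ is nonempty, choose $F_k\in\cF_k$ minimizing $o$, and put
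\[
t_k=o(F_k),\qquad \cF_{k+1}=\core(\cF_k-\{F_k\}).
\]
The process ends with some $\cF_{m+1}=\emptyset$, and we put $t_{m+1}=\infty$. The $t_k$ are non-negative and non-decreasing. By \eqref{eq:tau} we have $\tau(N)\le m$, but we will not bound $m$ itself: Section 6 saves some of these tunnels.

We first observe that
\begin{equation}\label{eq:Ft}
\cF(t)=\cF_k,\quad\text{where $k$ is the least index with $t_k\ge t$.}
\end{equation}
Indeed $\cF_k$ is reduced and its faces have $o\ge t$, so $\cF_k\subset\cF(t)$. Conversely $\cF(t)$ is reduced and omits $F_1,\ldots,F_{k-1}$, so by induction it lies in $\cF_2,\ldots,\cF_k$.

Let $k\le m$ and $t_k\le s<t_k+\delta$. By Corollary \ref{cor:two}, an edge of $P$ which meets $\{h\le s\}$ has valence zero or two in $\cF_k$. Form a graph with a vertex inside each face of $\cF_k$, and with an arc crossing each such edge of valence two and joining the vertices on its two sides. We embed this graph in $|\cF_k|$ away from the vertices of $P$.

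\begin{definition}
Let $W_k(s)$ be the component of this graph which contains the vertex in $F_k$. The \emph{wall} $W_k$ is the increasing union of the $W_k(s)$ for $s<t_k+\delta$, and its \emph{faces} are the faces containing its vertices.

Let $b_k$ be the least $b\in[0,\delta)$ for which $W_k(t_k+b)$ contains a loop that is not contractible in $N$. If there is none, let $b_k=\delta$. Put $a_k=a(b_k)$.
\end{definition}

The graph $W_k(t_k)$ has no arcs by Corollary \ref{cor:two}. So $b_k>0$, and $a_k$ is defined and non-negative.

\begin{lemma}\label{lem:allornone}
A reduced subset of $\cF_k$ contains either all of the faces of $W_k$ or none of them. In particular the faces of $W_k$ lie in $\cF_k-\cF_{k+1}$.
\end{lemma}

\noindent\emph{Proof:} If the subset contained just one of two faces joined by an arc of $W_k$, then the edge crossed by that arc would have valence one in it. The first statement follows since $W_k$ is connected. The second follows since $\cF_{k+1}$ is reduced and omits $F_k$. \qed

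\begin{proposition}\label{prop:b}
$2\pi\sum_{k=1}^m b_k\le\Vol(N)$.
\end{proposition}

\noindent\emph{Proof:} Let $t$ be regular, with $t_k<t<t_k+b_k$. Then $W_k(t)$ lifts homeomorphically to $\BH^3$. Let $W$ be the set of faces of $\tilde P$ which contain the vertices of one lift.

The lift of $F_k$ contains a point of height $t_k$ by Lemma \ref{lem:center}. Every other face of $W$ has an edge which meets $\{h\le t\}$, and hence meets $\{h<t\}$ since $t$ is regular. Moreover, any edge of a face of $W$ which meets $\{h<t\}$ is crossed by an arc of the lift, and so lies in two faces of $W$. Thus Lemma \ref{lem:wall} applies, and the faces of $W_k$ contribute at least $2\pi$ to $\Theta(t)$.

Distinct walls have no face in common by Lemma \ref{lem:allornone}. Integrating over $t$ and applying Lemma \ref{lem:integrals} completes the proof. \qed

\section{Cutting along annuli}

Proposition \ref{prop:b} says little about the walls for which $b_k$ is small. We will remove many of these at once by means of the following lemma, in which the number of annuli does not appear.

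\begin{lemma}\label{lem:annuli}
Let $Z\subset N$ be a compact $3$-dimensional submanifold such that the fundamental group of each component of $N-Z$ has non-abelian image in $\Gamma$. Let $A\subset Z$ be a disjoint union of properly embedded annuli and M\"obius bands whose cores are not contractible in $N$. Then
\[
\tau(Z)\le\tau(Z|A)+3G(\partial Z).
\]
\end{lemma}

\noindent\emph{Proof:} We first note that if a torus $T\subset Z$ contains a curve which is not contractible in $N$, then $T$ bounds a solid torus contained in $Z$. Indeed, $T$ does not lie in a ball, so it bounds a solid torus or a neighborhood of a cusp. This region has abelian fundamental group, so it contains no component of $N-Z$. It therefore lies in $Z$, and being compact it is a solid torus.

As $\Gamma$ is torsion-free, no curve of $\partial A$ is contractible in $N$. If such a curve lies on a torus of $\partial Z$, then the corresponding component of $Z$ is a solid torus. It has $\tau=0$, and we may ignore it. So assume that $\partial A$ lies on components of $\partial Z$ of genus at least two. A surface of genus $g\ge2$ carries at most $3g-3$ disjoint, non-parallel, essential curves. Hence $\partial A$ is contained in disjoint annuli $R_1,\ldots,R_v\subset\partial Z$, each containing at least one of its curves, with $v\le3G(\partial Z)$.

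Let $Y$ be a regular neighborhood in $Z$ of $A\cup R_1\cup\cdots\cup R_v$, and enlarge the $R_j$ so that their union is $Y\cap\partial Z$. The closure of $Z-Y$ is homeomorphic to $Z|A$. The manifold $Y$ is Seifert fibered, with the curves of $\partial A$ as regular fibers. So each component of $\partial Y$ is a torus containing a non-contractible curve.

For each component $Y_i$ of $Y$, choose a torus $T_i\subset\partial Y_i$ which contains some $R_j$, and let $V_i\subset Z$ be the solid torus that it bounds. Near $R_j$ only one side of $T_i$ lies in $Z$, so $V_i\supset Y_i$. The interior of $V_i$ misses $\partial Z$, so $V_i\cap\partial Z=T_i\cap\partial Z$. Any other component of $Y$ misses $T_i$ and meets $\partial Z$, and hence lies outside $V_i$. It follows that the $V_i$ are disjoint.

The $R_j$ on $T_i$ are disjoint essential annuli, so their complement in $T_i$ consists of equally many annuli, properly embedded in $Z$. Cut $Z$ along these complementary annuli, of which there are $v$ in all. The result consists of the solid tori $V_i$ and some of the components of the closure of $Z-Y$. Each cut costs at most one, so $\tau(Z)\le v+\tau(Z|A)$. \qed

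\begin{proposition}\label{prop:slab}
For every real $u$ and every $L>0$,
\[
\tau(\cF(u))\le\tau(\cF(u+L))+3G(u)+\#\{k: u+a_k\le t_k<u+L\}.
\]
\end{proposition}

\noindent\emph{Proof:} By \eqref{eq:Ft} we have $\cF(u)=\cF_p$ and $\cF(u+L)=\cF_q$, where $p\le k<q$ are exactly the indices with $u\le t_k<u+L$. Call such an index \emph{early} if $t_k<u+a_k$, and \emph{late} otherwise. The last term of the inequality counts the late indices.

Suppose $k$ is early. Then $a_k>0$, so $b_k<\delta$. The fundamental group of a graph is normally generated by embedded cycles, so $W_k(t_k+b_k)$ contains a simple closed curve $c_k$ which is not contractible in $N$. Let $e$ be an edge crossed by $c_k$. Two faces around a lift of $e$ come from $W_k$ and have $o\ge t_k$. By Corollary \ref{cor:two}, all the others have
\begin{equation}\label{eq:gone}
0\le o(F)\le t_k-a_k<u ,
\end{equation}
so they do not come from $\cF(u)$. Thus $|\cF(u)|$ is a surface near $c_k$. Since distinct walls share no face, it also follows that the curves $c_k$ for different early $k$ are disjoint. The interval bundles over these curves form a disjoint union $A$ of annuli and M\"obius bands, properly embedded in $Z=Z(\cF(u))$.

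We claim that
\begin{equation}\label{eq:cut}
\tau(Z)\le\tau(Z|A)+3G(u).
\end{equation}
This is trivial if there is no early index. Otherwise $u>0$ by \eqref{eq:gone}, so we may take $Z$ to be disjoint from $\{h\le0\}$. Each component of $N-Z$ contains an end of $N$, and hence a component of $\{h\le0\}$. By maximality, the image of its fundamental group contains the stabilizers of two tangent horoballs, and is not abelian. So Lemma \ref{lem:annuli} gives \eqref{eq:cut}.

The manifold $Z|A$ is a regular neighborhood of the polyhedron obtained by cutting $|\cF(u)|$ along the $c_k$. A face met by some $c_k$ is cut into two disks. Each has a free side and collapses into the $1$-skeleton. Hence $\tau(Z|A)\le\tau(\cF')$, where $\cF'$ is obtained from $\cF(u)$ by deleting the faces met by the $c_k$. Let $\cF''$ be obtained from $\cF'$ by deleting $F_k$ for each late $k$. By \eqref{eq:tau},
\[
\tau(Z|A)\le\tau(\core\cF'')+\#\{k:k\text{ is late}\}.
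\]

It remains to show that $\core\cF''=\cF_q$. The set $\cF''$ comes from $\cF_p$ by deleting a nonempty set of faces of $W_k$ for each $p\le k<q$. By Lemma \ref{lem:allornone} none of these faces is in $\cF_q$, so $\cF_q\subset\core\cF''$. Conversely, suppose $\core\cF''\subset\cF_k$ for some $p\le k<q$. As it omits a face of $W_k$, the same lemma shows that it omits $F_k$. It is therefore contained in $\cF_{k+1}$, and by induction in $\cF_q$. \qed

\section{Proof of Theorem \ref{thm:tunnel} and applications}

Fix $L>0$ and $s\in[0,L)$, and sum the inequality of Proposition \ref{prop:slab} over $u\in s+L\BZ$. We have $\tau(\cF(u))=\tau(N)$ for $u\le0$, while $\cF(u)$ is empty for large $u$. So the sum telescopes to
\[
\tau(N)\le3\sum_{u\in s+L\BZ}G(u)+\#\{k:r_k(s)\ge a_k\},
\]
where $r_k(s)\in[0,L)$ is the residue of $t_k-s$ modulo $L$. Averaging over $s$ gives
\begin{equation}\label{eq:average}
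\tau(N)\le\frac3L\int_{-\infty}^\infty G(t)\,dt+\frac1L\sum_{k=1}^m\max(0,L-a_k).
\end{equation}

We now choose $L$. If $x=e^{-2b}$, then $a(b)+6b=-\frac12\log\bigl(4x^6(1-x)\bigr)$, and the maximum of $x^6(1-x)$ on $[0,1]$ is $6^6/7^7$. So with
\[
L=\frac12\log\frac{7^7}{4\cdot6^6}=0.74226\ldots
\]
we have $L-a_k\le6b_k$ for every $k$. Inserting Corollary \ref{cor:gb} and Proposition \ref{prop:b} into \eqref{eq:average}, we obtain
\[
\tau(N)\le\frac{3+6}{2\pi L}\Vol(N).
\]
The coefficient is $1.9297\ldots$, which proves Theorem \ref{thm:tunnel}. \qed

\bigskip
\noindent\emph{Proof of Corollary \ref{cor:genus}:} The boundary of the handlebody complementary to a minimal tunnel system is a Heegaard surface of genus $\tau(N)+1$, both in $N$ and in every Dehn filling of $N$. The handlebody carries the fundamental group. This settles the cusped case.

For closed $M$ we quote three results. First, Gabai and Trnkov\'a \cite{gt}, completing the computer-assisted work of \cite{gmt}, proved that either $M$ is the manifold Vol3 or some closed geodesic $\gamma\subset M$ is the core of an embedded tube of radius $(\log3)/2$. Vol3 is a filling of a punctured torus bundle, so its genus is at most $3$ and the bound holds for it. Otherwise let $T$ be the maximal tube about $\gamma$, of radius $R\ge(\log3)/2$, and give $N=M-\gamma$ its complete hyperbolic metric. Second, the drilling estimate of Agol and Dunfield \cite[10.1]{ast}, in the form given in \cite[Section 3]{acs}, is
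\[
\Vol(N)\le\coth^3(2R)\left(\Vol(M)+\frac{\Vol(T)}{\cosh2R}\right).
\]
Third, Przeworski \cite[Corollary 4.4]{pr} showed that $\Vol(T)<0.91\Vol(M)$.

Since $\coth2R\le5/4$ and $\cosh2R\ge5/3$, we get $\Vol(N)<3.02\Vol(M)$, as in \cite{acs}. Hence $\tau(N)<5.83\Vol(M)$, and $M$ is a filling of $N$. \qed

\bigskip
The first paragraph of this proof does not require the filling to be hyperbolic, so it also gives:

\begin{corollary}
If a closed orientable $3$-manifold has Heegaard genus $g$, then every hyperbolic link in it has volume greater than $(g-1)/1.93$.
\end{corollary}

Agol, Leininger and Margalit \cite{alm} used their bound on homology to estimate stretch factors of pseudo-Anosov maps. Their argument now yields:

\begin{corollary}
Let $f$ be an orientation-preserving pseudo-Anosov map of the closed orientable surface $S$ of genus $g$, with stretch factor $\lambda$. If $f$ fixes a $k$-dimensional subspace of $H_1(S;\mathbb{R})$ pointwise, then
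\[
\log\lambda>\frac{k}{110(g-1)} .
\]
\end{corollary}

\noindent\emph{Proof:} The mapping torus $M$ has first Betti number at least $k+1$, so $k<5.83\Vol(M)$ by Corollary \ref{cor:genus}. Kojima and McShane \cite{km} proved that $\Vol(M)\le3\pi(2g-2)\log\lambda$, and $5.83\cdot6\pi<110$. \qed

\bigskip
Three problems are left open. The first is to find the best constant in Theorem \ref{thm:tunnel}. The second is to control the valence of the $2$-handles as well as their number, which would give a realistic bound, at every volume, on the size of a Mom structure in the sense of \cite{gmm}. The third is the remaining factor of two in Agol's conjecture. The proof of Theorem \ref{thm:cusps} considers only two cusps at a time. Lemmas \ref{lem:integrals} and \ref{lem:gb} apply equally to subgroups generated by more cusps, but relations in such a subgroup can lower the genus of the front, and we do not know how to account for them sharply.

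\begin{thebibliography}{99}

\bibitem{ad} C. Adams, \emph{Volumes of $N$-cusped hyperbolic $3$-manifolds}, J. London Math. Soc. (2) \textbf{38} (1988).

\bibitem{ag} I. Agol, \emph{The minimal volume orientable hyperbolic $2$-cusped $3$-manifolds}, Proc. Amer. Math. Soc. \textbf{138} (2010).

\bibitem{acs} I. Agol, M. Culler and P. Shalen, \emph{Dehn surgery, homology and hyperbolic volume}, Algebr. Geom. Topol. \textbf{6} (2006).

\bibitem{alm} I. Agol, C. Leininger and D. Margalit, \emph{Pseudo-Anosov stretch factors and homology of mapping tori}, J. London Math. Soc. (2) \textbf{93} (2016).

\bibitem{ast} I. Agol, P. Storm and W. Thurston, \emph{Lower bounds on volumes of hyperbolic Haken $3$-manifolds}, with an appendix by N. Dunfield, J. Amer. Math. Soc. \textbf{20} (2007).

\bibitem{bo} K. B\"or\"oczky, \emph{Packing of spheres in spaces of constant curvature}, Acta Math. Acad. Sci. Hungar. \textbf{32} (1978).

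\bibitem{cm} C. Cao and R. Meyerhoff, \emph{The orientable cusped hyperbolic $3$-manifolds of minimum volume}, Invent. Math. \textbf{146} (2001).

\bibitem{ep} D. Epstein and R. Penner, \emph{Euclidean decompositions of noncompact hyperbolic manifolds}, J. Differential Geom. \textbf{27} (1988).

\bibitem{gmm} D. Gabai, R. Meyerhoff and P. Milley, \emph{Minimum volume cusped hyperbolic three-manifolds}, J. Amer. Math. Soc. \textbf{22} (2009).

\bibitem{gmt} D. Gabai, R. Meyerhoff and N. Thurston, \emph{Homotopy hyperbolic $3$-manifolds are hyperbolic}, Ann. of Math. \textbf{157} (2003).

\bibitem{gt} D. Gabai and M. Trnkov\'a, \emph{Exceptional hyperbolic $3$-manifolds}, Comment. Math. Helv. \textbf{90} (2015).

\bibitem{gr} M. Gromov, \emph{Almost flat manifolds}, J. Differential Geom. \textbf{13} (1978).

\bibitem{gs1} R. Guzman and P. Shalen, \emph{The ratio of homology rank to hyperbolic volume, I}, J. Topol. Anal. (2025).

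\bibitem{gs2} R. Guzman and P. Shalen, \emph{The ratio of homology rank to hyperbolic volume, II}, arXiv:2207.00040.

\bibitem{kr} T. Kobayashi and Y. Rieck, \emph{A linear bound on the tetrahedral number of manifolds of bounded volume (after J{\o}rgensen and Thurston)}, arXiv:1205.2441.

\bibitem{km} S. Kojima and G. McShane, \emph{Normalized entropy versus volume for pseudo-Anosovs}, Geom. Topol. \textbf{22} (2018).

\bibitem{me} R. Meyerhoff, \emph{Sphere-packing and volume in hyperbolic $3$-space}, Comment. Math. Helv. \textbf{61} (1986).

\bibitem{pr} A. Przeworski, \emph{A universal upper bound on density of tube packings in hyperbolic space}, J. Differential Geom. \textbf{72} (2006).

\bibitem{sh} P. Shalen, \emph{Hyperbolic volume, Heegaard genus and ranks of groups}, Geom. Topol. Monogr. \textbf{12} (2007).

\bibitem{yo} K. Yoshida, \emph{The minimal volume orientable hyperbolic $3$-manifold with $4$ cusps}, Pacific J. Math. \textbf{266} (2013).

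\end{thebibliography}

\end{document}
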